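\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}

\title{Aspherical Lagrangians and real loci of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In any Fano manifold, a closed orientable aspherical monotone Lagrangian is homeomorphic to a flat manifold. Applied to real loci, this extends Comessatti's theorem from del Pezzo surfaces to Fano manifolds of every dimension.
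\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Fano manifold of complex dimension $n$, with a K\"ahler form $\omega$ in the class $c_1=c_1(X)$. A Lagrangian submanifold $L\subset X$ is \emph{monotone} if
$$\omega(A)=\mu(A)/2\qquad\text{for all }A\in\pi_2(X,L),$$
where $\mu$ is the Maslov index. The components of the real locus of a real Fano manifold are examples. Restrictions on the topology of such submanifolds go back to Comessatti \cite{Com}, who proved that an orientable component of a real rational surface is a sphere or a torus. Analogues in higher dimensions have been sought by both algebraic and symplectic means (see \cite{Kol01,Kha02,EGH,Fuk,Dam}).

We treat here the problem of determining which aspherical manifolds can occur. The answer is the one suggested by surfaces. All manifolds below are connected.

\begin{theorem}\label{thm:main}
Let $L$ be a closed orientable monotone Lagrangian in a Fano manifold $X$.
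\begin{enumerate}
\item If $L$ is aspherical, then $\pi_1(L)$ contains $\Z^n$ with finite index, and $L$ is homeomorphic to a flat manifold.
\item If $L$ is spin, the same conclusion holds for every closed orientable aspherical $n$-manifold which receives a map of non-zero degree from $L$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the quantum cohomology of $X$. The first assertion fails for non-orientable $L$, for non-monotone $L$, and for real loci of rationally connected varieties; see Examples \ref{ex:mon} and \ref{ex:real}.

Following Koll\'ar and Ruan \cite{Kol98,Ruan}, we extract symplectic information from rational curves through very general points. The relevant invariant is the \emph{quantum period}
$$G(t)=\sum_{d\geq0}G_dt^d=1+\sum_{d\geq2}\langle\tau_{d-2}\pt\rangle\,t^d .$$
We show that its differential equation detects the dimension of $X$.

\begin{theorem}\label{thm:log}
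Let $X$ be a Fano manifold of dimension $n\geq2$. There is a formal series $\sum_{d\geq0}t^dF_d(\log t)$, with polynomials $F_d$ and $\deg F_0=n$, which is annihilated by every operator in $\C[t]\langle t\partial_t\rangle$ annihilating $G$.
\end{theorem}

This is proved in Section \ref{sec:period}. In Section \ref{sec:lag} we express $G$ through a Laurent polynomial supported on a free abelian subgroup of the fundamental group. Theorem \ref{thm:log} forces this subgroup to have rank at least $n$, which gives Theorem \ref{thm:main}. Earlier work is discussed in Subsection \ref{sec:comparison}. Section \ref{sec:real} contains the application to real varieties (Corollary \ref{cor:real}).

\section{The quantum period of a Fano manifold}\label{sec:period}

This section is devoted to Theorem \ref{thm:log}. After some reminders, we consider the matrix of actual counts of rational curves through two general points. We show that it has infinite rank, and that it differs from the matrix of virtual counts by a matrix of finite rank. The theorem follows from these two facts.

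\subsection{Gromov--Witten invariants}
The \emph{degree} of a curve is its pairing with $c_1$. Correlators have genus $0$ and are summed over all curve classes. We write $(\,,)$ for the Poincar\'e pairing and $*$ for the small quantum product. Set
$$I(a,b)=\langle\tau_a\pt,\tau_b\pt\rangle ,$$
and define $v\in H^{\rm even}(X,\C)[[t]]$ by $(v,\gamma)=(\pt,\gamma)+\sum_{a\ge0}\langle\tau_a\pt,\gamma\rangle t^{a+1}$. Let $\mathrm{Gr}$ act by $i$ on $H^{2i}$. The string, divisor and topological recursion relations \cite[Chapter 10]{CK} give $(v,1)=G$ and
\begin{gather}
t\partial_tv=(t\,c_1*{}+\mathrm{Gr}-n)v,\label{eq:qde}\\
(t+s)\sum_{a,b\geq0}I(a,b)t^as^b=(v(t),v(s)).\label{eq:two}
\end{gather}
By \eqref{eq:qde}, the numbers $g_d=d!\,G_d$ grow at most exponentially.

Let $\Mb_d$ be the stack of stable maps of genus $0$ and degree $d$ with two markings $x_1,x_2$. Let $\Delta_j$ be the boundary divisor of nodes separating the markings, with degree $j$ on the side of $x_2$. By \cite{LP},
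\begin{equation}\label{eq:div}
\psi_1+\psi_2=\sum_{j\geq1}\Delta_j,\qquad d\psi_1=\ev_2^*c_1-\ev_1^*c_1+\sum_{j\geq1}j\Delta_j .
\end{equation}

Fix $\ell$ such that $-\ell K_X$ is very ample and $T_X(-\ell K_X)$ is globally generated. Then $\psi_i+2\ell\,\ev_i^*c_1$ is nef. Indeed, take a complete curve of stable maps. If the component of $x_i$ is generically contracted, $\psi_i$ comes from a space of stable curves. Otherwise, take general sections $\sigma,\sigma'$ of $-\ell K_X$. The leading Taylor coefficient at $x_i$ of $\sigma(\ev_i)\sigma'-\sigma'(\ev_i)\sigma$ is a non-zero section of $j\psi_i+2\ell\,\ev_i^*c_1$ for some $j\geq1$.

\subsection{Free curves}
Fix a very general pair $(p_1,p_2)\in X^2$. Rational curves through $p_i$ are free, and those through both points are very free \cite[II.3, IV.3]{Kol96}. In degree $d$ they depend on $d-2$ and $d-n-1$ parameters respectively. Rational curves of degree one lie in a closed subset missing $p_1$ and $p_2$.

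Let $P_d\subset\Mb_d$ be the closure of the locus of maps with smooth domain sending $x_1$ to $p_1$. Define $Q_d$ likewise, asking also that $x_2$ be sent to $p_2$. Set
$$E(a,b)=\int_{Q_d}\psi_1^a\psi_2^b\ \geq0,\qquad d=a+b+n+1 .$$

\begin{theorem}[{\cite[Lemmas 2.3 and 2.4]{Wu}}]
Consider the one-pointed stable maps of degree $d\geq2$ sending the marking to $p_1$. Then $G_d$ is the integral of $\psi^{d-2}$ over the closure of the maps with smooth domain. Moreover, $\psi$ has positive top degree on every subvariety whose general member has smooth domain and is birational onto its image.
\end{theorem}

Thus $G_d=\int_{P_d}\psi_1^{d-1}\geq0$. Since $X$ is rationally connected, it carries very free curves of arbitrarily large degree which are birational onto their images. Hence $G_d>0$ for infinitely many $d$, and $E(r-1,0)>0$ for some $r\geq1$.

We call the component carrying $x_i$ the \emph{root} $R_i$. Its \emph{side branches} are the trees attached to it which contain no marking. The \emph{flagged root} is the restriction of the map to $R_i$, together with all the special points of $R_i$. On the closure of a family with fixed dual graph, $\psi_i$ is pulled back from the moduli of flagged roots, after a generically finite cover.

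\begin{lemma}\label{lem:support}
Let $a,b\geq n$ and $d=a+b+n+1$. Let $Z$ be an integral cycle of dimension $a+b$ in the fibre of $\Mb_d$ over $(p_1,p_2)$. Suppose that its general member is reducible and that $\int_Z\psi_1^a\psi_2^b\neq0$. Then:
\begin{enumerate}
\item the roots are distinct and non-constant, and the pairs of flagged roots form a family of dimension $a+b$;
\item the other components have total degree at most $2n$;
\item $R_2$ and its side branches have total degree at least $b+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a given non-constant root, a side branch of degree one has finitely many possible attaching points. On a constant root it has none. So side branches of total degree $e$ add at most $e/2$ parameters to a flagged root. If $R_1=R_2$, there are therefore fewer than $d-n-1$ parameters, and the integral vanishes.

Hence $R_1\neq R_2$. Let $d_i$ be the degree of $R_i$, let $e_i$ be that of its side branches, and let $e$ be the remaining degree. Non-vanishing requires the dimension statement in (1), and
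$$a\leq d_1-1+e_1/2,\qquad b\leq d_2-1+e_2/2 .$$
This gives (3). Adding the inequalities gives $e+(e_1+e_2)/2\leq n-1$, hence (2). As $a,b\geq n$, it follows that $d_1,d_2>0$.
\end{proof}

\begin{proposition}\label{prop:infinite}
The matrix $(E(a,b))_{a,b\geq0}$ has infinite rank.
\end{proposition}

\begin{proof}
Below, $c$ and $C$ denote positive constants independent of $a,b,m$. We use repeatedly that, in a product of nef classes, one factor may be lowered by an effective divisor without increasing the product.

By \eqref{eq:div}, $d\psi_1-\psi_2$ is effective on $Q_d$ and $d\psi_1-\ev_2^*c_1$ is effective on $P_d$. For $d=a+j+n+1$ we get $E(a,j)\leq d^jE(a+j,0)\leq d^{j+n}G_d$. So, for fixed $j$,
\begin{equation}\label{eq:upper}
E(a,j)=E(j,a)\leq C\,g_{a+j+n+1}/(a+1)! .
\end{equation}

For a lower bound, fix $r$ with $E(r-1,0)>0$. Let $m$ be large and put
$$a=m+r-1,\qquad b=m-1,\qquad d=2m+n+r .$$
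Let $Z$ be the closure of the chains of two free curves from $p_1$ to $p_2$ of degrees $(m+n+r,m)$. Let $Z'$ be the closure of the chains of three free curves of degrees $(m,n+r,m)$. Such chains are unobstructed, so $Z'\subset Z\subset Q_d$ are successive boundary divisors.

On $Z$, let $\lambda$ be the nef class $\psi+2\ell\,\ev^*c_1$ of the first component at the node. Apply \eqref{eq:div} to that component. It shows that $Cm\psi_1-\lambda$ and $Cm\psi_1-Z'$ are effective. Therefore
$$E(a+1,b)+E(a,b+1)\geq\int_Z\psi_1^a\psi_2^b\geq(Cm)^{-r}\int_{Z'}\psi_1^{m-1}\psi_2^{m-1}\lambda^{r-1}.$$
The first two factors are top-degree classes on the moduli of the two outer components. For general outer components, the two nodes form a pair of points specializing to $(p_1,p_2)$. So the last integral equals $G_m^2E(0,r-1)$, and
\begin{equation}\label{eq:lower}
(a+1)!\,(b+1)!\,\big(E(a+1,b)+E(a,b+1)\big)\geq c\,g_m^2 .
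\end{equation}

Suppose that $E$ has finite rank. Then $E(a,b)=\sum_{i,j\leq C}c_{ij}E(a,i)E(j,b)$ for all $a,b$, with fixed $c_{ij}$. By \eqref{eq:upper}, the left side of \eqref{eq:lower} is at most $Cm^{-1}\max_{1\leq j\leq C}g_{m+j}^2$. Thus
$$\max_{1\leq j\leq C}g_{m+j}\geq c\sqrt m\,g_m$$
for all large $m$. Iterating from an index with $g_m>0$ contradicts the exponential bound on $g_d$.
\end{proof}

\subsection{Virtual and actual counts}
Reducible curves may move in families of excess dimension, so $I$ and $E$ need not agree.

\begin{proposition}\label{prop:finite}
The matrix $I-E$ has finite rank.
\end{proposition}

We compare the spaces $\Mb_d$ through an auxiliary stack. Fix $d_0$. Let $\mathfrak M$ be the stack of two-pointed prestable curves of genus $0$ whose components carry non-negative weights with sum $d_0$ \cite{Cos}. We require components of weight zero, other than $R_1$, to have three special points. This stack is smooth and of finite type. For $d\leq d_0$, weighting by degree and adding $d_0-d$ on $R_1$ defines a morphism $\Mb_d\to\mathfrak M$.

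For a node $\nu$, let $C_\nu$ be the side of $\nu$ away from $x_1$, and let $w_\nu$ be its weight. On the universal curve, consider the Cartier divisor
$$D=\ell\sum_\nu w_\nu C_\nu .$$
Its support is the union of the components other than $R_1$. On such a component, of weight $w$, the bundle $\cO(-D)$ has degree $\ell w$.

The morphism $D\to\mathfrak M$ is proper of Tor-amplitude one. By \cite[Theorem 5.1.1]{HLP}, the derived stack over $\mathfrak M$ of maps $g:D\to X$ is algebraic. Its relative tangent complex is $R\Gamma(D,g^*T_X)$, so it is quasi-smooth. Let $\cY$ be the open part where the degrees of $g$ equal the weights. Over smooth curves $D$ is empty and $\cY\to\mathfrak M$ is an isomorphism. Let $\Theta\subset\cY$ be the closure of this open set.

Restriction to $D$ defines $q:\Mb_d\to\cY$ for every $d\leq d_0$. It is quasi-smooth, with relative tangent complex $R\Gamma(C,f^*T_X(-D))$. We use rational Chow groups of stacks in the sense of \cite{Khan}. They have localization sequences and homotopy invariance, and they have functorial quasi-smooth pull-backs compatible with base change. In particular $q^![\cY]^{\rm vir}=[\Mb_d]^{\rm vir}$.

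\begin{lemma}\label{lem:theta}
Let $Z\subset q^{-1}(\Theta)$ be an integral substack dominating $X^2$. Suppose that its general member has distinct non-constant roots. Then, over $(p_1,p_2)$, the pairs of flagged roots depend on at most $d-n-2$ parameters.
\end{lemma}

\begin{proof}
Let $f:C_0\to X$ be the generic member, over a large algebraically closed field $K\supset\C$. Since $q(f)\in\Theta$, there are a smoothing $C$ of $C_0$ over $K[[t]]$ and a map $g:D\to X$ which agrees with $f$ on $D\cap C_0$.

\emph{Extending $g$.} We have $H^1(\cO_D)=0$, so line bundles on $D$ are determined by their degrees. Thus $\cO_D(-D)\simeq g^*\cO(-\ell K_X)$. For $j\geq1$, the bundle $g^*T_X(-jD)$ on $D$ is then globally generated. Hence its $H^1$ vanishes, and its sections surject onto those over $D\cap R_1$. So $g$ extends successively to all $jD$, in agreement with $f$ on $C_0$.

Let $f_i=f|_{R_i}$ have degree $d_i$, and let $e$ be the degree of the part of $C_0$ between the roots. Contracting all components but the roots gives a family whose special fibre $\bar C_0=R_1\cup R_2$ has one node $o$. Its complete local ring at $o$ is
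$$A=K[[x,y,t]]/(xy-t^m),$$
where $x,y$ are affine coordinates on the roots with poles at the markings. By Grothendieck's existence theorem, $g$ defines a morphism on the part of $C$ over $\operatorname{Spec}A$. Let $\mathcal F$ be the reflexive $A$-module of sections of $g^*T_X$ on the punctured spectrum.

\emph{A subsheaf.} View $\mathcal E=f_1^*T_X\oplus f_2^*T_X$ as a sheaf on $\bar C_0$. The module $\mathcal F/t\mathcal F$ is torsion-free, so it consists of meromorphic sections of $\mathcal E$ at $o$. Let $\mathcal G\subset\mathcal E$ be the subsheaf of sections whose germ at $o$ lies in $\mathcal F/t\mathcal F$.

Choose $n$ sections of $g^*T_X$ over $\operatorname{Spec}A$ which are generically independent on both roots. Let their determinant vanish to order $o_i$ on $R_i$ at the node, and have $z$ zeros on the generic fibre. Intersecting its divisor with $C_0$ gives $z=o_1+o_2+e$. The quotient $\mathcal F/A^n$ is flat of rank $z$ over $K[[t]]$. So $(A/t)^n$ has colength $z$ in $\mathcal F/t\mathcal F$, while its colength in the completion of $\mathcal E_o$ is $n+o_1+o_2$. Thus $\mathcal E/\mathcal G$ has length at least $n-e$, and
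$$\chi(\mathcal G)\leq d_1+d_2+e+n .$$

\emph{Counting parameters.} A derivation $\delta$ of $K/\C$ acts on $A$ through the coefficients. Applying it to $g$ gives an element of $\mathcal F$. Therefore $(\delta f_1,\delta f_2)\in H^0(\mathcal G)$. As $Z$ dominates $X^2$, these sections generate $\mathcal G$ at $x_1$ and at $x_2$. Since $\bar C_0$ has genus zero, $H^1(\mathcal G)=0$.

It follows that the field of definition of $(f_1,f_2)$ has transcendence degree at most $\chi(\mathcal G)$. We may rescale $x$ and $y$ by independent transcendentals, adjusting $t$. So forgetting the coordinates removes two parameters, and fixing $(p_1,p_2)$ removes $2n$. The side branches add at most $d-d_1-d_2-e$ flags. The total is at most $d-n-2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Let $S$ be the finite-dimensional space spanned by the sequences
$$a\mapsto\langle\tau_{a+j}\pt,\gamma_1,\dots,\gamma_k\rangle,\qquad -1\leq j\leq3n+1,\quad k\leq2n+1,\quad\gamma_i\in H^*(X).$$
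Fix $b\geq n$ and a finite set of integers $a\geq n$. It suffices to show that on this set $a\mapsto I(a,b)-E(a,b)$ agrees with an element of $S$. Take $d_0$ larger than all the degrees $d=a+b+n+1$.

Over a dense open subset of $X^2$, the class $q^![\Theta]$ is the class of the closure of the maps with smooth domain, plus a cycle of reducible maps in $q^{-1}(\Theta)$. By Lemmas \ref{lem:support} and \ref{lem:theta}, it contributes exactly $E(a,b)$ to $I(a,b)$. It remains to study $[\cY]^{\rm vir}-[\Theta]$. This class is supported over reducible curves and does not depend on $a$.

Consider a gluing map which attaches $k\geq1$ branches of given weights to a curve containing $x_1$. Let $\iota:\cY'\to\cY$ be its base change. Let $\mathcal B$ be the product of the spaces of stable maps of the branches, and let $\rho:\cY'\to\mathcal B$ be the restriction map, which is quasi-smooth. We claim that every class supported over reducible curves is a sum of classes
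\begin{equation}\label{eq:terms}
\iota_*(\psi_1^j\cap\rho^!\zeta),\qquad\zeta\in A_*(\mathcal B),
\end{equation}
where $j=0$ unless $x_2$ lies on a branch.

Look at the open part of $\cY'$ where the curve containing $x_1$ is smooth. There, extending a map from the branches to $D$ takes two steps. One chooses jets on $R_1$ at the nodes, which is a tower of affine bundles. One then extends over the derived structure of $D$, which is a torsor under a vector bundle stack, since $H^2$ vanishes on a curve. Finally, the moduli stack of $R_1$ with its special points is $B\mathbb G_m$ if there are two of them, and is open in an affine space otherwise. By homotopy invariance, the classes $\psi_1^j\cap\rho^!\zeta$ span the Chow groups of this open part. The same holds over any locally closed substack of $\mathcal B$.

So a class supported on curves with at least $i$ nodes is a sum of classes \eqref{eq:terms} and of a class supported on curves with at least $i+1$ nodes. The number of nodes is bounded, and the claim follows.

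Now pull back \eqref{eq:terms} by $q$ and integrate against $\psi_1^a\psi_2^b\,\ev_1^*\pt\,\ev_2^*\pt$. If $x_2$ lies on a branch, the splitting axiom gives a combination of invariants $\langle\tau_{a+j}\pt,\gamma_1,\dots,\gamma_k\rangle$ with coefficients independent of $a$. By Lemma \ref{lem:support}, it vanishes unless that branch has degree at least $b+1$ and the others have total degree at most $2n$. In that case $k\leq2n+1$ and the invariants have degree at most $a+n$, whence $j\leq n+k$. The sequence lies in $S$.

If $x_2$ lies on no branch, we get invariants $\langle\tau_a\pt,\tau_b\pt,\gamma_1,\dots,\gamma_k\rangle$. Lemma \ref{lem:support} lets us assume $1\leq k\leq2n$. As there is a third marking, topological recursion writes these as sums of products
$$\langle\tau_{a-1}\pt,\dots\rangle\,\langle\tau_b\pt,\gamma_1,\dots\rangle .$$
These sequences lie in $S$ too.
\end{proof}

\subsection{Proof of Theorem \ref{thm:log}}
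By Propositions \ref{prop:infinite} and \ref{prop:finite}, the matrix $I$ has infinite rank. Let $V\subset H^{\rm even}(X)\otimes\C(t)$ be the subspace cut out by all $\C(t)$-linear relations among the components of $v$. It is preserved by the connection \eqref{eq:qde}. Write $v=\sum h_ie_i$, where $(e_i)$ is a polynomial basis of $V$ and $h_i\in\C((t))$. The $h_i$ are linearly independent over $\C(t)$.

Suppose that $(v(-t),e_j(t))=0$ for all $j$. Then every polynomial $(e_i(t),e_j(s))$ is divisible by $t+s$. By \eqref{eq:two}, $I$ would have finite rank. So $v(-t)$ is not orthogonal to $V$.

By homogeneity of the quantum product, the solutions of \eqref{eq:qde} are
$$w_\alpha=t^{\mathrm{Gr}-n}U(t)\,e^{c_1\log t}\alpha,\qquad\alpha\in H^{\rm even}(X),$$
for a matrix power series $U$ with $U(0)=1$. Here $v=w_{\pt}$. Since $V$ is spanned by solutions, it contains some $w_\alpha$ with $(v(-t),w_\alpha(t))\neq0$. By \eqref{eq:qde}, this pairing is a constant multiple of $t^{-n}$. Letting $t\to0$ shows that the constant is $(\pt,\alpha)$. Thus $\alpha$ has a non-zero component in $H^0$.

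As $c_1^n\neq0$, the series $(w_\alpha,1)$ has the form $\sum t^dF_d(\log t)$ with $\deg F_0=n$. By \eqref{eq:qde}, a differential equation for $G=(v,1)$ is a linear relation among the components of $v$. It is therefore satisfied by $(w_\alpha,1)$. \qed

\section{Monotone Lagrangians}\label{sec:lag}

We now turn to Theorem \ref{thm:main}. We introduce the disc potential, compute its period, and then deduce the theorem. We may assume $n\geq2$.

To treat both assertions at once, let $\varphi:L\to M$ be a map of non-zero degree to a closed oriented aspherical manifold. Assume that $w_2(L)=\varphi^*w_2(\xi)$, where $\xi$ is trivial or is the stable tangent bundle of $M$. Replacing $M$ by a finite cover, we arrange that $\pi_1(L)$ surjects onto $\pi=\pi_1(M)$. The group $\pi$ is torsion-free. We use the usual transversality, compactness and gluing theorems in the monotone setting \cite{MS,BC}, and the orientations of \cite[Chapter 8]{FOOO}. The \emph{degree} of a disc is its area, which is an integer since $L$ is orientable.

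\subsection{The disc potential}
Fix a spin structure on $TL\oplus\varphi^*\xi$. Let $\hat\pi$ be the extension of $\pi$ by $\{\pm1\}$ acting on the spin structure of $\xi$ over the universal cover $\tilde M$. Suppose that the boundary of a disc, mapped to $M$, lifts to a path from $\tilde x$ to $\eta\tilde x$. Then a lift $\hat\eta\in\hat\pi$ of $\eta$ orients the moduli space at this disc.

Let $W(\hat\eta)$ be the signed number of such holomorphic discs of degree one, with a boundary marking at a generic point of $L$, for a generic tame structure $J_1$. These discs do not bubble in one-parameter families. So $W$ is independent of the point and of its lift $\tilde x$. It is thus invariant under conjugation. It has finite support, and it changes sign with the lift $\hat\eta$. Let $\Gamma\subset\pi$ be generated by the image of its support.

\begin{lemma}
We have $\Gamma\simeq\Z^k$ for some $k$, and $\hat\pi\to\pi$ splits over $\Gamma$.
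\end{lemma}

\begin{proof}
The generators have finite conjugacy classes, so the centralizer $\pi'$ of $\Gamma$ has finite index in $\pi$. By Schur's theorem $[\Gamma,\Gamma]$ is finite, hence trivial.

Put $M'=\tilde M/\pi'$. Two elements of $\Gamma$ define a map $h:T^2\times M'\to M'$ inducing multiplication on fundamental groups. Then $(\mathrm{pr}_1,h)$ is a homotopy self-equivalence of $T^2\times M'$, so it preserves $w_2$. Hence $h^*w_2(\xi)$ vanishes on $T^2\times\pt$. This means that lifts of the two elements commute.
\end{proof}

We fix a splitting and regard $W$ as a Laurent polynomial in $k$ variables. We absorb in $W$ the universal sign in the orientation of disc bubbling.

\subsection{The period of the potential}

\begin{theorem}\label{thm:period}
For every $d$, the constant term of $W^d$ equals $d!\,G_d$.
\end{theorem}

\begin{proof}
Let $d\geq1$. We define a count depending on a radius $R$, show that it is constant, and evaluate it for small and for large $R$.

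\emph{Step 1: configurations.} Choose a generic path $(J_r)_{r\geq0}$ of tame structures, constant near $0$ and equal to $J_1$ for $r\geq1/2$. At $y\in\C$ we use $J_r$ with $r=|y|/\min(1,R)$. Fix a generic $c\in(0,1/2)$. A \emph{configuration} consists of:
\begin{itemize}
\item a holomorphic disc $u:\{|y|\leq R\}\to X$ with boundary on $L$, of degree $m\leq d$;
\item $d-m$ unordered \emph{punctures} $y_i\in\C$ with $|y_i|\geq R$, labelled by elements $\eta_i$ of the support of $W$;
\item a lift $\tilde u:\R\to\tilde M$ of $\theta\mapsto\varphi(u(Re^{\sqrt{-1}\theta}))$ such that $\tilde u(\theta+2\pi)=(\prod\eta_i)^{-1}\tilde u(\theta)$.
\end{itemize}
We work modulo the action of the group $\pi$, which translates $\tilde u$ and conjugates the labels. The weight of a configuration is $\prod W(\eta_i)$. We require the measure $\nu=u^*\omega+\sum\delta_{y_i}$ to satisfy
\begin{equation}\label{eq:norm}
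\int\frac{|y|^2}{1+|y|^2}\,d\nu=c .
\end{equation}
Modulo rotations of $\C$, the expected dimension is $n+2d-2$.

The rotational symmetry does not spoil transversality (compare \cite{FHS}). Let $u$ be non-constant. Suppose that for all $y$ in an open set, $u(y)=u(y')$ for some $y'\neq y$ with $|y'|=|y|$. Then $y\mapsto y'$ is holomorphic on a smaller open set, so it is a rotation. By unique continuation, $u$ is invariant under it. Hence discs without such a symmetry are regular for a generic path. A disc with a symmetry of order $j\geq2$ comes from one of degree $m/j$, so these discs have codimension at least two. Constant discs are regular.

We compactify by Gromov limits. Of a bubble tree we remember only its position and degree, as an atom of $\nu$, and the jump it causes in $\tilde u$. By \eqref{eq:norm}, all atoms lie in $|y|<1$, so the resulting space is compact.

\emph{Step 2: the count.} Choose arguments $\theta_i$ of the $y_i$. The map
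$$w(\theta)=\prod_i\eta_i^{\lfloor(\theta-\theta_i)/2\pi\rfloor}\,\tilde u(\theta)$$
is periodic, and it is well defined up to a deck transformation. Take a compactly supported smooth function $\chi\geq0$ on $\tilde M$ whose translates sum to $1$. The averages over $\theta$ of $\chi(\gamma^{-1}w(\theta))$, for $\gamma\in\pi$, define a point of the simplex with vertex set $\pi$. The group acts freely on this simplex and $\tilde M$ is contractible. So the simplex has an equivariant piecewise smooth map to $\tilde M$. We obtain a point $\beta\in M$. It is invariant under rotations and continuous on the compactification.

No point of the compactification is fixed by all rotations. Indeed, $u$ would be constant and all the mass would sit at $0$, against \eqref{eq:norm}. The angular Fourier coefficients of $\nu$ and of $h\circ u$, for $h\in C^\infty(X)$, averaged against radial cut-off functions, are continuous and equivariant. By compactness, finitely many of positive weight have no common zero. Raising them to a common weight $j$ gives a rotation-invariant map $\Phi$ to a projective space.

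We count with weights the configurations, modulo rotation, for which $\beta$ is a generic point and $\Phi$ lies in a generic linear subspace of codimension $d-1$. Let $N_R$ be this number divided by $j^{d-1}$.

\emph{Step 3: invariance.} An interior bubble tree of degree $e$ lowers the dimension by at least $2e-2$. If $e=1$, its attaching point must also meet a sphere of Chern number one, a condition of codimension two. A boundary bubble tree of degree $e$ lowers the dimension by at least $2e-1$, and by at least three if it contains a sphere. So the only strata of codimension one are those with one puncture on $|y|=R$, and those with one disc bubble of degree one.

For the latter, fix the main disc, the attaching point and the jump $\eta$. Neither $\beta$ nor $\Phi$ depends on the bubble, and the signed number of bubbles is $W(\eta)$. If $\eta$ is outside the support of $W$, these ends cancel each other. Otherwise they cancel the end where the bubble is replaced by a puncture labelled $\eta$, which has the same $\nu$ and $w$. Thus $N_R$ is independent of $R$. It is also independent of $\Phi$, since two choices are homotopic through their join.

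\emph{Step 4: small $R$.} As $R\to0$, the measures $\nu$ approach sums of $d$ unit masses, not all at $0$. So for small $R$ the moments $\int y^i\,d\nu$, for $1\leq i\leq d$, have no common zero. They define a map to the weighted projective space $\PP(1,\dots,d)$, which has degree $1/d!$, and we use them to define $\Phi$.

Take the point of this space given by $d$ general non-zero points of $\C$. For small $R$, a configuration above it has these $d$ points as punctures, so $u$ is constant. For fixed labels, $\beta$ is homotopic to $\varphi$ as a function of this constant, on the finite cover of $L$ where the labels are defined. The labels have product $1$. Hence $N_R$ is $\deg\varphi/d!$ times the constant term of $W^d$.

\emph{Step 5: large $R$.} For $R\geq1$ there are no punctures. As $R\to\infty$, less than one unit of energy can escape to infinity by \eqref{eq:norm}, so none does. The boundary shrinks to a point, and the limit is a sphere with $u(\infty)\in L$. Bubbling is again of codimension two. Conversely, each regular such sphere glues to a constant disc, compatibly with orientations. So $N_R$ is $\deg\varphi$ times the corresponding count of spheres with $u(\infty)$ fixed.

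Move this point to $p_1$, and deform $(J_r)$ generically to the integrable structure. The dimension estimates persist along the way. They also hold at the end, because curves through $p_1$ are free and meet the locus of degree-one curves in finitely many points. Put $x_1=\infty$ and $x_2=0$. Condition \eqref{eq:norm} fixes the scale of $y$, so the spheres modulo rotation form a dense open subset of $P_d$. The map $\Phi$ extends continuously to $P_d$ and pulls $\cO(1)$ back to $j\psi_1$. Therefore
$$N_R=\deg\varphi\int_{P_d}\psi_1^{d-1}=\deg\varphi\cdot G_d .$$
Comparing with Step 4 proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first bound the number of variables.

\begin{lemma}\label{lem:variables}
Let $W$ be a Laurent polynomial in $k$ variables such that $W^d$ has constant term $g_d$ for all $d$. Then $k\geq n$.
\end{lemma}

\begin{proof}
Adding a variable if necessary, assume $k\geq1$. For small $s$, the series $\hat G(s)=\sum g_ds^d$ is the integral of $(1-sW)^{-1}$ times the invariant volume form over the compact torus $T^k$. This torus is a cycle in $U_s=(\C^*)^k\setminus W^{-1}(1/s)$. The periods of this form over $H_k(U_s)$ make up the solution space of a regular singular operator
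$$\mathcal P=\sum_{j=0}^rs^j\mathcal P_j(s\partial_s).$$
Consider the exact sequence
$$H_{k-1}(W^{-1}(1/s))\to H_k(U_s)\to H_k((\C^*)^k).$$
The last map is split by the invariant cycle $T^k$. On the first term, the monodromy around $s=0$ has Jordan blocks of size at most $k$, by the monodromy theorem for smooth, possibly non-proper, families \cite[\S14]{Katz}. So the formal solutions of $\mathcal P$ have degree at most $k-1$ in $\log s$.

We have $\sum_j\mathcal P_j(d-j)g_{d-j}=0$. Hence
$$\sum_j\mathcal P_j(d-j)\,(d-j)(d-j-1)\cdots(d-r+1)\,G_{d-j}=0$$
for all $d$; when $d<r$, every term vanishes. This is a differential equation for $G$. Write the series of Theorem \ref{thm:log} as $\operatorname{Res}_{\epsilon=0}\sum_{d\geq0}b_d(\epsilon)t^{d+\epsilon}$, where $b_0$ has a pole of order $n+1$. Since it solves this equation,
$$\sum_j\mathcal P_j(d-j+\epsilon)\frac{\Gamma(d-j+1+\epsilon)}{\Gamma(d-r+1+\epsilon)}\,b_{d-j}(\epsilon)$$
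is regular at $\epsilon=0$; here $\Gamma(\cdot)$ is Euler's function. Multiply by the regular function $\epsilon\Gamma(d-r+1+\epsilon)$. We find that $\mathcal P$ annihilates
$$\operatorname{Res}_{\epsilon=0}\sum_{d\geq0}\epsilon\,\Gamma(d+1+\epsilon)\,b_d(\epsilon)\,s^{d+\epsilon}.$$
This series involves $(\log s)^{n-1}$. Thus $n-1\leq k-1$.
\end{proof}

By Theorem \ref{thm:period} and Lemma \ref{lem:variables}, the group $\Gamma\simeq\Z^k$ has $k\geq n$. The $n$-manifold $\tilde M/\Gamma$ is homotopy equivalent to $T^k$. So $k=n$ and this manifold is compact, that is, $\Gamma$ has finite index.

The fundamental group of the given aspherical manifold is therefore torsion-free and virtually $\Z^n$. By Bieberbach theory, it is the fundamental group of a closed flat manifold. The two manifolds are homeomorphic, by \cite{FH} for $n\geq5$, by \cite{FQ} for $n=4$, and by geometrization for $n\leq3$. \qed

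\subsection{Comparison with previous results}\label{sec:comparison}

\subsubsection{Aspherical Lagrangians}
Viterbo and Eliashberg excluded negatively curved Lagrangians of dimension at least three from uniruled manifolds \cite{Kha02,EGH}. Fukaya \cite{Fuk} found, for aspherical spin Lagrangians in $\C^n$ and $\PP^n$, a non-trivial element of $\pi_1$ whose centralizer has finite index; see also \cite{Irie}, and \cite{Dam} for the monotone case. The use of conjugation invariance of disc counts comes from these works. They produce one virtually central direction, whereas Theorem \ref{thm:main} produces $n$.

\begin{example}\label{ex:mon}
The product of a circle with a closed orientable surface of any genus has a Lagrangian embedding in $\C^3$ (see \cite{Fuk}), hence in a Darboux chart of any Fano threefold. By Theorem \ref{thm:main}, no embedding in a Fano threefold is monotone when the genus is at least two.
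\end{example}

\subsubsection{Periods}
For tori, Theorem \ref{thm:period} is due to Tonkonog \cite[Theorem 1.1]{Ton}, who proved it by neck stretching. Our argument needs no curvature assumption on $L$. For tori, Lemma \ref{lem:variables} adds the following.

\begin{corollary}
For a monotone Lagrangian torus in a Fano manifold of dimension $n\geq2$, the Newton polytope of the disc potential is $n$-dimensional and has the origin in its interior.
\end{corollary}

\begin{proof}
The constant terms of the powers involve only the monomials on the smallest face containing the origin. By Lemma \ref{lem:variables}, this face exists and has dimension $n$.
\end{proof}

\subsubsection{Point descendants}
The positivity of $G_d$ is due to Wu \cite{Wu}, who attributes the case of pseudoindex at least two to a preprint of OpenAI. Lemma \ref{lem:support} follows his dimension count for flagged roots. He also proves positivity of two-point invariants under a bound on the loci of non-free curves, which holds when the pseudoindex is at least $n/2$ \cite[Theorem 4.1]{Wu}. Propositions \ref{prop:infinite} and \ref{prop:finite} require no such bound.

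\section{Real Fano manifolds}\label{sec:real}

We end with the extension of Comessatti's theorem.

\begin{corollary}\label{cor:real}
Let $X$ be a smooth Fano variety over $\R$, and let $L$ be an orientable component of $X(\R)$. If $L$ is aspherical, it is homeomorphic to a flat manifold. If $L$ is spin, every closed orientable aspherical manifold receiving a map of non-zero degree from $L$ is homeomorphic to a flat manifold.
\end{corollary}

\begin{proof}
By averaging, choose a K\"ahler form in $c_1$ which changes sign under complex conjugation. Then $L$ is Lagrangian. Gluing a disc $A$ to its conjugate gives a sphere of area $2\omega(A)$ and Chern number $\mu(A)$. So $L$ is monotone, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{example}\label{ex:real}
The real locus of $(\PP^1)^n$ is a torus, so flat manifolds occur in every dimension.

Let $S$ be the blow-up of $\PP^2$ at two real points. It is a del Pezzo surface, and $S(\R)$ is non-orientable of Euler characteristic $-1$. So orientability is needed.

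The real locus of the rational threefold $\PP(\cO_S\oplus K_S)$ is a circle bundle over $S(\R)$. Its vertical tangent bundle has first Stiefel--Whitney class $w_1(S(\R))$. This real locus is therefore orientable and aspherical, and its fundamental group is not virtually abelian. So the Fano hypothesis cannot be weakened to rational connectedness.
\end{example}

\end{document}
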